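# An O(log log m) Truthful Mechanism for Liquid Welfare with Subadditive Bidders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a universally truthful mechanism for combinatorial auctions with $m$ items, subadditive valuations and private budgets. It approximates the optimal liquid welfare within a factor $O(\log\log m)$, using $O(\log\log m)$ budget-constrained demand queries per bidder. Fotakis, Lotidis and Podimata proved a factor $O(\log m)$, and outlined $O(\sqrt{\log m})$, for the smaller class of XOS valuations. Our result is also new without budgets. There it improves the $O((\log\log m)^3)$ bound of Assadi, Kesselheim and Singla for subadditive bidders, and it reaches the ratio that Rubinstein and Singla recently obtained for XOS bidders. The mechanism also works online when bidders arrive in random order.

## 1. Introduction

### 1.1 The problem

There is a set $M$ of $m$ indivisible items, and there are $n$ bidders. Bidder $i$ has a private valuation $v_i:2^M\to\mathbb R_{\ge0}$ and a private budget $B_i\in(0,\infty]$. Section 6 explains why zero budgets must be excluded.

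Valuations are monotone, satisfy $v_i(\emptyset)=0$, and are *subadditive*: $v_i(S\cup T)\le v_i(S)+v_i(T)$. This class strictly contains the XOS valuations (maxima of additive functions), which strictly contain the submodular ones.

A bidder who receives $S$ and pays $P$ has utility $v_i(S)-P$ if $P\le B_i$, and $-\infty$ otherwise. Her *liquid valuation* is
$$w_i(S)=\min\{v_i(S),B_i\}.$$
It is also monotone and subadditive, because $\min\{x+y,B\}\le\min\{x,B\}+\min\{y,B\}$ for $x,y\ge0$. The *liquid welfare* [8] of disjoint bundles $S_1,\dots,S_n$ is $\sum_iw_i(S_i)$, and $\mathrm{OPT}$ denotes its maximum. When all budgets are infinite, liquid welfare is social welfare.

A randomized mechanism is *universally truthful* if, for every outcome of its coins, reporting the true valuation and budget is a dominant strategy.

We use the query model of [11]. Write $p(S)=\sum_{j\in S}p_j$. A *budget-constrained demand query* specifies a set $X\subseteq M$ and item prices $p\geq 0$, and returns
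$$D_i(X,p)\in\arg\max\{v_i(S)-p(S): S\subseteq X,\ p(S)\le B_i\}.$$
Ties are broken by an arbitrary fixed rule. For $B_i=\infty$ this is the usual demand query. We may also ask a bidder for the number $w_i(M)$.

### 1.2 Previous results

The table lists ratios of universally truthful mechanisms that use polynomially many queries.

| Reference | Valuations | Budgets | Ratio |
|---|---|---|---|
| Dobzinski [4] | subadditive | no | $O(\log m\log\log m)$ |
| Krysta, Vöcking [12] | XOS | no | $O(\log m)$ |
| Dobzinski [5] | XOS | no | $O(\sqrt{\log m})$ |
| Fotakis, Lotidis, Podimata [11] | XOS | private | $O(\log m)$; $O(\sqrt{\log m})$ outlined |
| Assadi, Singla [2] | XOS | no | $O((\log\log m)^3)$ |
| Assadi, Kesselheim, Singla [1] | XOS | no | $O((\log\log m)^2)$ |
| Assadi, Kesselheim, Singla [1] | subadditive | no | $O((\log\log m)^3)$ |
| Rubinstein, Singla [14] | XOS | no | $O(\log\log m)$ |
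| **This paper** | **subadditive** | **private** | $O(\log\log m)$ |

As of October 2026, [13] lists the bound of [1] as the best known for subadditive bidders.

### 1.3 Our result

**Theorem 1.** *Let $H=\lceil\log_2(\lfloor\log_2m\rfloor+2)\rceil$. For subadditive bidders with private budgets, there is a universally truthful mechanism whose expected liquid welfare on every instance is at least*
$$\frac{\mathrm{OPT}}{1024\,H}=\Omega\!\left(\frac{\mathrm{OPT}}{\log\log m}\right).$$
*The mechanism is individually rational, respects all budgets, and runs in polynomial time. It asks each bidder either for $w_i(M)$ or for at most $32H$ budget-constrained demand sets. It can be run online if $n$ is known and the bidders arrive in uniformly random order.*

The theorem improves on previous work in two ways.

1. **Liquid welfare.** It improves the main theorem of [11] exponentially and extends it from XOS to all subadditive valuations.
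2. **Social welfare.** With infinite budgets, it improves the best ratio for subadditive bidders from $O((\log\log m)^3)$ to $O(\log\log m)$, using ordinary value and demand queries. In particular, the theorem does not follow by adapting a known mechanism to budgets in the manner of [11].

For subadditive bidders, $O(\log\log m)$ is also the best ratio known for posted item prices when valuations are drawn from *known* independent distributions [9, 13]. Theorem 1 attains this ratio with adaptive prices and no prior. For XOS bidders without budgets, it matches the ratio of [14] and does not improve it. Whether a constant ratio is possible remains open.

### 1.4 The idea

An XOS bidder keeps a constant fraction of her value if each item of her optimal bundle is available and cheap with constant probability. This fails for subadditive bidders when the events are correlated across items. Correlation is hard to avoid, since earlier bidders choose which sets to buy.

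We simulate $K=O(\log\log m)$ markets, each holding one copy of every item. One random market is real. The markets share a single price vector, which evolves over $R=O(\log\log m)$ rounds. The price rule has two guarantees that hold for every item and every sequence of purchases:

- the item is sold in at most a quarter of the markets;
- the item is overpriced in at most a quarter of the rounds.

When a bidder arrives, each item is shown to her in only one market, chosen with fresh randomness. In the analysis we pair each market with a round. Each item then lands in a favorable pair with probability at least $1/2$, *independently* of the other items. Subadditivity shows that the $K$ pairs together offer a constant fraction of her optimal value. The only nonconstant loss comes from making just one market real.

Several ingredients come from earlier work. Updating prices after purchases that are only simulated is due to Krysta and Vöcking [12]. Searching through $O(\log m)$ price levels with random groups of bidders is from [2, 1]. Estimating the scale from a sample, with a separate sale of the grand bundle, goes back to [7]. Independent thinning of bundles was used for subadditive bidders in [10, 6]. The new ingredients are the parallel markets with fresh random placement, the price rule with its two deterministic guarantees, and the pairing argument.

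## 2. Two elementary facts

The first fact is essentially [11, Lemma 3.3].

**Lemma 2.** *If $S=D_i(X,p)$, then*
$$w_i(S)\ge p(S),\tag{1}$$
$$w_i(S)\ge w_i(T)-p(T)\quad\text{for every }T\subseteq X.\tag{2}$$

*Proof.* We have $p(S)\le B_i$, and comparison with the empty set gives $p(S)\le v_i(S)$. This proves (1).

Inequality (2) is immediate if $w_i(T)\le p(T)$ or if $w_i(S)=B_i$. Otherwise $p(T)<w_i(T)\le B_i$, so $T$ is affordable, and
$$w_i(S)=v_i(S)\ge v_i(S)-p(S)\ge v_i(T)-p(T)\ge w_i(T)-p(T).\qquad\square$$

The second fact is standard; see [10].

**Lemma 3.** *Let $w$ be monotone and subadditive. If a random set $T\subseteq O$ contains each element of $O$ independently with probability at least $1/2$, then $\mathbb E[w(T)]\ge w(O)/2$.*

*Proof.* By monotonicity we may assume that all the probabilities equal $1/2$. Then $T$ and $O\setminus T$ have the same distribution, and $w(T)+w(O\setminus T)\ge w(O)$. $\square$

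## 3. The price rule

Write $[t]=\{1,\dots,t\}$ and set
$$L=\lfloor\log_2m\rfloor+1,\qquad H=\lceil\log_2(L+1)\rceil,\qquad R=8H,\qquad K=4R=32H.$$
Thus $2^L>m$ and $2^H>L$.

Time is divided into $R$ rounds. Each item has a state $(a,k)$, initially $(0,H)$. Its current *level* is $a+2^k$, and its price will be exponential in its level. The item is offered for sale only while its level is at most $L$. The state changes in two ways.

- **After a sale:** $(a,k)\leftarrow(a+2^k,\ k+1)$.
- **After each round:** $k\leftarrow\max\{k-1,0\}$.

So $a$ is the level of the most recent sale, or $0$ if there has been none. The step $2^k$ doubles after a sale, as in doubling search [3], and halves as time passes.

Let $a^*$ be the value of $a$ after all $R$ rounds. Call the item *overpriced* at a given moment if its level exceeds $a^*+1$. Call a round *bad* for the item if the item is overpriced at some moment of that round. These notions depend on the whole run and are used only in the analysis.

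**Lemma 4.** *For every possible sequence of sales, the item is sold at most $R$ times, and at most $2H$ rounds are bad for it.*

*Proof.* A sale requires $2^k\le L<2^H$, and hence $k\le H-1$. Therefore $k$ never exceeds its initial value $H$. Each sale increases $k$ by one, and $k$ is decreased by one at most $R$ times. So there are at most $R$ sales.

The value $a$ never decreases. An overpriced item is therefore not sold, since the sale would make $a>a^*$. Hence in a bad round the item is still overpriced at the end of the round, just before $k$ is decreased. Call the value of $k$ at that moment the *type* of the round. Since $a\le a^*$ and $a+2^k>a^*+1$, the type lies in $[H]$.

Suppose that three bad rounds have the same type $\kappa$. Let $a_1,a_2,a_3$ be the values of $a$ at their ends, in chronological order. After each of these rounds, $k$ drops to $\kappa-1$. It can return to $\kappa$ only through a sale made when $k=\kappa-1$, and such a sale adds $2^{\kappa-1}$ to $a$. Thus
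$$a^*\ge a_3\ge a_2+2^{\kappa-1}\ge a_1+2^{\kappa}>a^*+1,$$
a contradiction. So each of the $H$ types occurs at most twice. $\square$

## 4. The mechanism

With probability $3/4$ we run **Markets**, and with probability $1/4$ we run **Bundle**. Both use an arbitrary order of the bidders, fixed in advance. A maximum over the empty set is $0$. Bidders receive nothing and pay nothing unless stated otherwise.

### Markets

1. Draw the following independently.
   - For each bidder $i$, a label $\lambda_i$. It equals $0$ with probability $1/2$, and equals each $r\in[R]$ with probability $1/(2R)$.
   - For each bidder $i$ and item $j$, a uniformly random ordering $\sigma_{ij}$ of $[K]$.
   - A uniformly random *real market* $c^*\in[K]$.

2. Let $z=\max\{w_i(M):\lambda_i=0\}$. If $z=0$, stop. Otherwise define the price of level $\ell$ to be
$$\pi(\ell)=2^\ell z/m.$$

3. For each item $j$, set $(a_j,k_j)=(0,H)$ and $F_j=[K]$. The set $F_j$ records the markets in which $j$ is unsold.

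4. For $r=1,\dots,R$, process the bidders with label $r$ in the fixed order. For each such bidder $i$:

   a. Give each item $j$ with $a_j+2^{k_j}\le L$ the price $p_j=\pi(a_j+2^{k_j})$. Place it in the first market of $\sigma_{ij}$ that belongs to $F_j$. Let $X_{i,c}$ be the set of items placed in market $c$.

   b. Ask for $S_{i,c}=D_i(X_{i,c},p)$ for every $c\in[K]$. Each query uses the bidder's full budget.

   c. Give the bidder $S_{i,c^*}$ and charge her $p(S_{i,c^*})$.

   d. For every $c\in[K]$ and $j\in S_{i,c}$, record a *sale of $j$ in market $c$*. That is, remove $c$ from $F_j$ and set $(a_j,k_j)\leftarrow(a_j+2^{k_j},k_j+1)$.

   After round $r$, even if it had no bidders, set $k_j\leftarrow\max\{k_j-1,0\}$ for every item $j$.

Each item is shown to a bidder in at most one market, so she causes at most one sale of it. Every item therefore follows the rule of Section 3. By Lemma 4 we always have $|F_j|\ge K-R>0$, so step 4a is well defined.

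### Bundle

1. Put each bidder in a sample independently with probability $1/2$. Let $z$ be the largest value of $w_i(M)$ in the sample.
2. Set $P=z$ or $P=2z$ according to a fair coin.
3. Sell all of $M$ at price $P$ to the first unsampled bidder with $w_i(M)\ge P$ and $w_i(M)>0$, if there is one.

**Lemma 5.** *The mechanism outputs disjoint bundles, is universally truthful and individually rational, and respects all budgets.*

*Proof.* Fix all the coins.

Consider Markets. Once item $j$ is given to a bidder, $c^*$ leaves $F_j$, so $j$ is never given out again. A bidder with label $0$ receives nothing and pays nothing, whatever she reports.

For any other bidder $i$, the scale $z$, the set $X_{i,c^*}$ and the prices she faces depend only on the coins and on the reports of bidders handled before her. Under any report she receives some subset of $X_{i,c^*}$ at these prices. Under the true report she receives a best affordable subset, which is at least as good as the empty set. Her answers in the other markets affect only later bidders.

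In Bundle, a bidder's report affects neither the price nor whether the offer reaches her. If $w_i(M)\ge P$, buying is affordable and gives nonnegative utility. If $w_i(M)<P$, buying is unaffordable or gives negative utility. If $w_i(M)=0$, then $v_i(M)=0$ because $B_i>0$, so declining is optimal. Thus step 3 makes an optimal decision for her. $\square$

The query and running-time bounds in Theorem 1 are immediate from the description.

## 5. The approximation guarantee

Fix an optimal allocation $(O_1,\dots,O_n)$. Let $W=\max_iw_i(M)$, and fix a bidder $i^*$ who attains this maximum. We may assume $W>0$, since otherwise $\mathrm{OPT}=0$.

### 5.1 Analysis of Markets

Let $\mathcal E$ be the event $\lambda_{i^*}=0$, which has probability $1/2$. On $\mathcal E$ we have $z=W$, whatever the other labels are.

For a run in which $\mathcal E$ holds, define the simulated welfare
$$V_i=\sum_{c=1}^Kw_i(S_{i,c}),\qquad V=\sum_iV_i,$$
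where $V_i=0$ if $\lambda_i=0$. Let $a_j^*$ be the final value of $a_j$, and put
$$\theta_j=\pi(a_j^*+1).$$

The next lemma shows that the numbers $\theta_j$ bound the prices outside bad rounds, and that their sum is controlled by the simulated welfare.

**Lemma 6.** *The following hold in every run in which $\mathcal E$ occurs.*

*(a) If round $r$ is not bad for item $j$, then throughout round $r$ the level of $j$ is at most $L$ and its price is at most $\theta_j$.*

*(b) $\theta(M)\le 2W+2V$.*

*Proof.* (a) We have $\pi(L)=2^LW/m>W$. By (1), no item is sold at level $L$, so $a_j^*\le L-1$. In a round that is not bad for $j$, its level is at most $a_j^*+1\le L$. Its price is therefore at most $\theta_j$.

(b) If $j$ is never sold, then $\theta_j=2W/m$. Otherwise $\theta_j$ is twice the price of the last sale of $j$. Applying (1) to every $S_{i,c}$ shows that the prices of all sales in all markets sum to at most $V$. $\square$

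The following lemma is the main step.

**Lemma 7.** *For every bidder $i\ne i^*$,*
$$\mathbb E[V_i\mid\mathcal E]\ \ge\ \tfrac14\,w_i(O_i)-\mathbb E[\theta(O_i)\mid\mathcal E].$$

*Proof.* Fix the labels and orderings of all bidders other than $i$, with $\lambda_{i^*}=0$, and call this data $\omega$. The simulation now depends only on $\lambda_i$ and $\sigma_i=(\sigma_{ij})_{j\in M}$.

**Step 1: a reference run.** The *reference run* is the run with $\lambda_i=0$. It does not use $\sigma_i$, so it is determined by $\omega$. Let $\theta^0$ be its vector $\theta$.

Call a pair $(r,c)\in[R]\times[K]$ *good for item $j$* if, in the reference run, round $r$ is not bad for $j$ and $j$ is never sold in market $c$. The good pairs are determined by $\omega$.

**Step 2: what bidder $i$ can buy.** Let $S^{r,c}$ be the set $S_{i,c}$ in the run with $\lambda_i=r$. Let $\gamma_j$ be the first entry of $\sigma_{ij}$. The variables $\gamma_j$ are independent and uniform on $[K]$. Define
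$$T^{r,c}=\{j\in O_i:\ \gamma_j=c\text{ and }(r,c)\text{ is good for }j\}.$$

The run with $\lambda_i=r$ has the same scale $z=W$ as the reference run. So the two runs agree until bidder $i$'s turn in round $r$.

Consider an item $j\in T^{r,c}$ at that moment. By Lemma 6(a), applied to the reference run, its level is at most $L$ and its price is at most $\theta_j^0$. Moreover $c\in F_j$, and $c$ is the first entry of $\sigma_{ij}$. So $j$ is placed in market $c$. Hence $T^{r,c}\subseteq X_{i,c}$, and (2) gives
$$w_i(S^{r,c})\ge w_i(T^{r,c})-\theta^0(T^{r,c}).\tag{3}$$
This holds for all $r$, all $c$ and every value of $\sigma_i$.

**Step 3: pairing markets with rounds.** Fix a shift $s\in[R]$. For $c\in[K]$, let $\rho_s(c)$ be the element of $[R]$ congruent to $c+s$ modulo $R$. Since $K=4R$, each round equals $\rho_s(c)$ for exactly four markets $c$.

By Lemma 4, an item $j$ has at most $2H$ bad rounds and is sold in at most $R$ markets. So the number of markets $c$ for which $(\rho_s(c),c)$ is not good for $j$ is at most
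$$4\cdot2H+R=K/2.\tag{4}$$

The sets $T^{\rho_s(c),c}$, for $c\in[K]$, are pairwise disjoint. Their union is
$$T_s=\{j\in O_i:\ (\rho_s(\gamma_j),\gamma_j)\text{ is good for }j\}.$$
Given $\omega$, the event $j\in T_s$ depends only on $\gamma_j$. These events are therefore independent across $j\in O_i$, and by (4) each has probability at least $1/2$. Lemma 3 gives
$$\mathbb E_{\sigma_i}[w_i(T_s)]\ge \tfrac12 w_i(O_i).$$

Summing (3) over the pairs $(\rho_s(c),c)$, and using subadditivity and disjointness, we get
$$\sum_{c=1}^Kw_i\big(S^{\rho_s(c),c}\big)\ \ge\ w_i(T_s)-\theta^0(O_i).$$
Taking expectations,
$$\sum_{c=1}^K\mathbb E_{\sigma_i}\big[w_i(S^{\rho_s(c),c})\big]\ \ge\ \tfrac12w_i(O_i)-\theta^0(O_i).\tag{5}$$

**Step 4: averaging.** Each pair $(r,c)$ satisfies $r=\rho_s(c)$ for exactly one shift $s$. Also, $\lambda_i=r$ with probability $1/(2R)$, independently of $\sigma_i$. Summing (5) over $s$ and dividing by $2R$ gives
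$$\mathbb E[V_i\mid\omega]=\frac1{2R}\sum_{r=1}^R\sum_{c=1}^K\mathbb E_{\sigma_i}[w_i(S^{r,c})]\ \ge\ \tfrac14w_i(O_i)-\tfrac12\theta^0(O_i).$$

With probability $1/2$ we have $\lambda_i=0$, and then the actual run is the reference run. Since $\theta$ is nonnegative in every run,
$$\tfrac12\theta^0(O_i)\le\mathbb E[\theta(O_i)\mid\omega].$$
Combining the last two inequalities and averaging over $\omega$ proves the lemma. $\square$

**Proposition 8.** *The expected liquid welfare of Markets is at least $(\mathrm{OPT}-9W)/(24K)$.*

*Proof.* Sum Lemma 7 over $i\ne i^*$. The bundles $O_i$ are disjoint and $w_{i^*}(O_{i^*})\le W$. Together with Lemma 6(b), this gives
$$\mathbb E[V\mid\mathcal E]\ \ge\ \frac{\mathrm{OPT}-W}4-\mathbb E[\theta(M)\mid\mathcal E]\ \ge\ \frac{\mathrm{OPT}-W}4-2W-2\,\mathbb E[V\mid\mathcal E].$$
Hence $\mathbb E[V\mid\mathcal E]\ge(\mathrm{OPT}-9W)/12$.

The sets $S_{i,c}$ do not depend on $c^*$, which is uniform on $[K]$. So, conditional on $\mathcal E$, the real liquid welfare $\sum_iw_i(S_{i,c^*})$ has expectation $\mathbb E[V\mid\mathcal E]/K$. The claim follows because $\Pr[\mathcal E]=1/2$ and liquid welfare is always nonnegative. $\square$

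### 5.2 Analysis of Bundle

**Proposition 9.** *The expected liquid welfare of Bundle is at least $W/16$.*

*Proof.* Let $W'=\max_{i\ne i^*}w_i(M)$. With probability at least $1/4$, bidder $i^*$ is unsampled and $z=W'$. Condition on this event.

Suppose $W>2W'$. If the coin selects $P=2z$, then $i^*$ is the only bidder who meets the conditions of step 3, and the liquid welfare is $W$.

Suppose $W\le2W'$. If the coin selects $P=z$, then the bundle is sold, because $i^*$ meets the conditions. The buyer has liquid value at least $W'\ge W/2$.

In both cases the expected liquid welfare is at least $\frac14\cdot\frac12\cdot\frac W2$. $\square$

### 5.3 Proof of Theorem 1

By Propositions 8 and 9, the expected liquid welfare is at least
$$\frac34\cdot\frac{\mathrm{OPT}-9W}{24K}+\frac14\cdot\frac W{16}
=\frac{\mathrm{OPT}}{32K}+W\Big(\frac1{64}-\frac9{32K}\Big).$$
Since $K=32H\ge32$, the last term is nonnegative. The expected liquid welfare is therefore at least $\mathrm{OPT}/(1024H)$. Lemma 5 gives feasibility and the incentive properties.

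It remains to give the online implementation. The analysis holds for every fixed order of the bidders, so it also holds when that order is uniformly random. In that case, list the bidders by label, breaking ties by the random order. By symmetry, this list is a uniformly random permutation, and it is independent of the numbers $n_0,\dots,n_R$ of bidders with each label.

The online mechanism draws $(n_0,\dots,n_R)$ from its multinomial distribution in advance. It gives label $0$ to the first $n_0$ arrivals, label $1$ to the next $n_1$, and so on. This reproduces the joint distribution of the labels and the processing order. Each bidder's bundle and payment are determined when she arrives. Bundle is implemented in the same way, with a sample of binomial size. $\square$

## 6. Two remarks on the model

**Other utility functions.** The welfare analysis uses the bidders' demand sets only through (1) and (2). It therefore also covers value maximizers with return-on-investment constraints.

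Precisely, let bidder $i$ have a private parameter $\alpha_i\in[0,1]$. Let her utility be $v_i(S)-\alpha_iP$ if $P\le w_i(S)$, and $-\infty$ otherwise. Let $D_i$ return a best bundle for this utility. Then (1) holds by the constraint. In the nontrivial case of (2) we have $p(T)<w_i(T)$ and $w_i(S)=v_i(S)$. So $T$ satisfies the constraint, and
$$w_i(S)\ge v_i(S)-\alpha_ip(S)\ge v_i(T)-\alpha_ip(T)\ge w_i(T)-p(T).$$
In both branches, each bidder still receives a best option from a menu that she cannot influence. Hence Theorem 1 holds for any mixture of such bidders.

**Zero budgets.** If zero budgets are allowed, then no universally truthful, individually rational mechanism with nonnegative payments has a ratio below $n$, even for one item.

To see this, let every bidder value the item at $1$, and fix the coins. Suppose all bidders other than $i$ have budget $0$. By truthfulness, all budgets with which $i$ wins lead to the same payment $t_i$. Put $t_i=\infty$ if she never wins. If $t_i=0$, truthfulness forces $i$ to win when all budgets are $0$. So $t_i=0$ for at most one bidder. Taking probabilities over the coins,
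$$\lim_{\varepsilon\downarrow0}\sum_i\Pr[t_i\le\varepsilon]=\sum_i\Pr[t_i=0]\le1.$$
Thus some bidder wins with probability at most $1/n+o(1)$ when she alone has a positive budget $\varepsilon\to0$. In that instance she is the only source of liquid welfare.
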